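\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\R{\mathbf R}\def\C{\mathbf C}
\def\A{\mathbf A}\def\Af{\mathbf A_f}\def\Qb{\overline{\mathbf Q}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\GU{\mathrm{GU}}
\def\Hc{\mathcal H}\def\Fc{\mathcal F}\def\ep{\varepsilon}
\def\diag{\operatorname{diag}}\def\tr{\operatorname{tr}}
\def\Sym{\operatorname{Sym}}\def\Gr{\operatorname{Gr}}\def\reg{r_{\mathcal D}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

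\title[Beilinson's formula for $\GU(2,2)$]{Beilinson's regulator formula for the exterior square motives of $\GU(2,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Beilinson's formula, up to a non-zero algebraic factor, for the near-central value of the exterior square $L$-function of a conjugate self-dual cusp form on $\GL_4$ over an imaginary quadratic field. The form has weight zero and trivial central character, and we allow every Dirichlet twist outside a self-dual case. The motivic classes are push-forwards of modular units to the Shimura fourfold of $\GU(2,2)$. We show that their regulators do not vanish and identify the period which appears with the one predicted by Deligne and Beilinson.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation.}
Beilinson's conjecture expresses a non-critical value of a motivic $L$-function as the determinant of a regulator, measured against a rational structure built from periods. For Shimura varieties, the basic examples are modular curves and their products (\cite{Bei}) and Hilbert modular surfaces (\cite{Kin}). For larger groups, such as $\mathrm{GSp}_4$ (\cite{Lem}), $\GU(2,1)$ (\cite{PS2}) and $\mathrm{GSp}_6$ (\cite{BCLR}), regulators have been written as an $L$-value times further factors, typically a Fourier coefficient of a non-holomorphic cusp form and an archimedean integral. To pass from such an identity to the conjecture, one has to show that these factors are non-zero and equal to the predicted period.

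In \cite{Cau}, Cauchi constructed norm-compatible classes of degree $5$ and twist $3$ on the Shimura fourfold of $\GU(2,2)$ from Faltings' Eisenstein classes, and asked how they are related to the exterior square $L$-function. Behind this lies the question whether motivic cohomology in that bidegree accounts for the $L$-value as Beilinson predicts. We answer this question, using modular units in place of Faltings' classes.

\subsection{Main results.}
Let $F$ be an imaginary quadratic field with quadratic character $\ep$. Throughout, $\Pi$ is a cuspidal automorphic representation of $\GL_4(\A_F)$ which is conjugate self-dual, has trivial central character and is cohomological for the trivial coefficient system. Let $\chi$ be a Dirichlet character of conductor $m$, and let $\chi_F$ be its base change. We assume that
\begin{equation}\tag{H}\label{H}
\chi^2\ne1\qquad\text{or}\qquad \Pi^\vee\not\simeq\Pi\otimes\chi_F .
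\end{equation}
Some such condition is needed to exclude a pole at $s=1$. We write $a\sim b$ if $a\in\Qb^\times b$, and $L^S$ for an $L$-function with the Euler factors at a large finite set $S$ removed.

Let $Y_{/\Q}$ be the Shimura variety of $\GU(2,2)$ of sufficiently small principal level and $\overline Y$ a smooth projective toroidal compactification. Hecke correspondences cut out of $H^4(Y)$ the exterior square motive $M$ of $\Pi$, which has rank $12$ over $\Q$ (\S\ref{coh}). The Deligne cohomology of $M\otimes\chi$ in twist $3$ has dimension two, and its determinant contains Deligne's $\Qb$-line $\mathscr D(M,\chi)$ (\S\ref{del}).

\begin{thma}\label{A}
Assume \eqref{H}. Then $L^S(1,\Pi,\wedge^2\otimes\chi_F)$ is finite and non-zero, and there are classes
\[z_1,z_2\in H^5_{\mathcal M}\big(\overline Y_{\Q(\mu_m)},\Q(3)\big)\otimes\Qb ,\]
on which $\operatorname{Gal}(\Q(\mu_m)/\Q)$ acts through $\chi$, such that
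\[\Qb\cdot\reg(z_1)\wedge\reg(z_2)=L^S(1,\Pi,\wedge^2\otimes\chi_F)\cdot\mathscr D(M,\chi).\]
\end{thma}

There is no hypothesis on the ramification of $\Pi$, and no period or central value is assumed to be non-zero. The theorem is the weak form of Beilinson's conjecture modulo $\Qb^\times$. It does not bound the rank of motivic cohomology from above, and we do not show that the classes extend to a regular integral model.

Theorem \ref{A} follows from a finer statement. Half of the $(2,2)$-forms attached to $\Pi$ make up a space $\Hc_+$, which is the sum of the contributions of two cuspidal representations $\sigma$ and $\sigma\otimes\ep$ of $\GU(2,2)$. Their $L$-functions of degree six satisfy
\begin{equation}\label{factor}
L^S(s,\sigma\otimes\chi)\,L^S(s,\sigma\otimes\ep\chi)=L^S(s,\Pi,\wedge^2\otimes\chi_F).
\end{equation}
Certain Fourier coefficients of a form in $\Hc_+$ are elliptic cusp forms of weight $4$. We call the form \emph{arithmetic} if these have algebraic $q$-expansions. Let $Q_4$ and $Q_3$ be the Petersson norms of de Rham rational classes of types $(4,0)$ and $(3,1)$ attached to $\Pi$.

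\begin{thma}[Theorems \ref{period} and \ref{integral}]\label{B}\leavevmode
\begin{enumerate}
\item The arithmetic forms are a $\Qb$-structure on $\Hc_+$, and every non-zero arithmetic form satisfies $\langle\omega,\omega\rangle\sim\pi^{-10}Q_3Q_4$.
\item Assume \eqref{H}, and let $Y_H\to Y$ be the Shimura surface of $\GL_2\times_{\det}\GL_2$. For $\omega$ arithmetic in $\sigma$ and $u$ one of the modular units attached to $\chi$ in \S\ref{units},
\[\int_{Y_H(\C)}\log|u|\cdot\omega\ \in\ \pi^{-6}L^S(1,\sigma\otimes\chi)\,\Qb ,\]
and the integral is non-zero for some $\omega$ and $u$.
\end{enumerate}
\end{thma}

The integral in (2) is a unitary form of that of Bump and Friedberg (\cite{BF}). Pollack and Shah gave another integral for this $L$-function (\cite{PS1}). Cauchi, Graham and Shah have announced an Euler system for exterior square motives of $\GU(2,2)$. We have not seen their manuscript, and we claim no priority for the choice of classes. The new points here are the non-vanishing and the period relation.

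For the non-vanishing we use Fourier--Jacobi coefficients, in the spirit of Saha's work on fundamental Fourier coefficients (\cite{Sah}). Jiang and Zhang proved the corresponding statement for globally generic representations (\cite{JZ}), and ours are not generic. For the period relation we follow Harris' idea of comparing periods by theta lifting (\cite{Ha2}): we show that an algebraic $(3,1)$-class lifts to $\pi$ times an arithmetic $(2,2)$-form. The elements of $\Hc_+$ are quaternionic modular forms. That such forms have holomorphic Fourier coefficients was observed for $\SO(4,4)$ in \cite{JMNPR}, and examples on $\mathrm U(2,n)$ with algebraic coefficients were lifted from $\mathrm U(1,1)$ in \cite{HMY}. We use the endoscopic classification of \cite{Art} and \cite{Mok}.

\subsection{Structure of the paper.}
In \S\ref{prelim} we define $M$, its periods and the line $\mathscr D$. In \S\ref{fourier} we study Fourier coefficients of $(2,2)$-forms, and in \S\ref{thetasec} we prove the period relation. In \S\ref{classes} we construct the motivic classes and compute their regulators. An archimedean integral is treated in the appendix.

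\section{Preliminaries}\label{prelim}

\subsection{The groups}
Write $F=\Q(\delta)$ with $\delta=i\sqrt d$, and let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. We regard $\chi$ as an idele class character with $\chi_p(p)=\chi(p)$ for $p\nmid m$. Adelic quotients $[\,\cdot\,]$ carry probability measures, unless we say otherwise.

Let $J=\mat0{1_2}{-1_2}0$ and $G=\{g\in\operatorname{Res}_{F/\Q}\GL_4: g^*Jg=\nu(g)J\}$. Let $Z$ be its centre and $U=\ker\nu$. For $X$ Hermitian put
\[n(X)=\mat1X01,\qquad m(a,\lambda)=\mat{\lambda a}00{(a^*)^{-1}},\qquad t(\lambda)=m(1,\lambda),\]
and for $a\in\GL_{2/\Q}$ put $\iota(a)=m(a,\det a^{-1})$. Let $N=\{n(X)\}$.

We embed $H=\GL_2\times_{\det}\GL_2$ in $G$ by letting the $i$-th factor act on the basis vectors $e_i,e_{i+2}$. Let $N_i$ be the upper unipotent subgroup of that factor, and let $U_2\simeq\mathrm U(1,1)$ be the subgroup of $U$ fixing $e_1$ and $e_3$.

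The group $\{\det=\nu^2\}/\mathbf G_m$ is a quasi-split $\SO_6$ which is isogenous to $G/Z$. In it, $H/\mathbf G_m$ and $\iota(\mathrm{PGL}_2)$ are a split $\SO_4$ and a split $\SO_3$. For a representation $\sigma$ of $G/Z$, we denote by $L^S(s,\sigma\otimes\chi)$ the twisted standard $L$-function of $\SO_6$.

Let $K_\infty=U(\R)\cap\mathrm U(4)\simeq\mathrm U(2)\times\mathrm U(2)$. In $\operatorname{Lie}(U)_\C=M_4(\C)$, the two factors of $K_\infty$ and the two halves of $\mathfrak p=\mathfrak p_+\oplus\mathfrak p_-$ are given by
\[k_\pm(A)=\tfrac12\mat A{\mp iA}{\pm iA}A,\qquad p_\pm(A)=\tfrac12\mat A{\pm iA}{\pm iA}{-A},\qquad A\in M_2(\C).\]
Algebraic vectors of $\bigwedge^4\mathfrak p$ are taken with respect to $M_4(\Qb)$.

\subsection{The cohomology of the Shimura variety}\label{coh}
We have $Y(\C)=G(\Q)\backslash G(\A)/\C^\times K_\infty K$, where $K$ is the level. A $4$-form is a $K_\infty$-equivariant map $v\mapsto\omega(v)$ from $\bigwedge^4\mathfrak p$ to functions on $G(\Q)\backslash G(\A)$.

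The representation $\Pi$ is tempered (\cite{Car}). By \cite{Mok}, the discrete automorphic representations of $U$ with base change $\Pi$ are the restricted tensor products of members of its local $L$-packets. Each is cuspidal and has multiplicity one.

The archimedean packet consists of six discrete series. We label each by the signs which distribute $(\frac32,\frac12,-\frac12,-\frac32)$ between the two factors of $K_\infty$. Each contributes one line to $(\mathfrak g,K_\infty)$-cohomology, of the following type:
\[\begin{array}{cccccc}
{+}{+}{-}{-}&{+}{-}{+}{-}&{+}{-}{-}{+}&{-}{+}{+}{-}&{-}{+}{-}{+}&{-}{-}{+}{+}\\
(4,0)&(3,1)&(2,2)&(2,2)&(1,3)&(0,4).
\end{array}\]
Only those of types $(3,1)$ and $(1,3)$ are generic. At a finite place there is one generic member for each Whittaker datum (\cite{Ato}). So the generic members $\rho_f$ of the finite adelic packet form one orbit under conjugation by $G(\Af)$.

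Let $\Hc^{p,q}=\Hc^{p,q}(\Pi)$ be the space of harmonic cusp forms of type $(p,q)$, of any level and with trivial central character, on which $U(\Af)$ acts through these generic members. Write $\Hc^{2,2}=\Hc_+\oplus\Hc_-$, where $\Hc_+$ belongs to ${+}{-}{-}{+}$.

\begin{lemma}\label{two}
Each of the six spaces $\Hc_\pm$ and $\Hc^{p,4-p}$ $(p\ne2)$ has the form $\sigma_f\oplus(\sigma_f\otimes\ep\circ\nu)$, with irreducible and non-isomorphic summands.
\end{lemma}

\begin{proof}
The group $G^1=\ker(\ep\circ\nu)=G(\Q)Z(\A)U(\A)$ has index two in $G(\A)$. By Hasse's norm theorem, automorphic forms with trivial central character on $G^1$ and on $U(\A)$ are the same. So each generic $\rho_f$ occurs twice in the space. An irreducible constituent $\sigma_f$ contains each generic $\rho_f$ once, hence the space has length two. It remains to exclude $\sigma_f\simeq\sigma_f\otimes\ep\circ\nu$.

By \cite{Art}, $\sigma$ transfers through $\SO_6$ to an isobaric sum $\Psi$ of self-dual cuspidal representations. Its base change $\Psi_F$ is the exterior square lift of $\Pi$ (\cite{Kim}), whose archimedean parameter contains each of $(z/\bar z)^{\pm2}$ once.

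Suppose that $\Psi\simeq\Psi\otimes\ep$. The constituent of $\Psi$ which carries these two characters is then invariant under the twist, so its base change is $\Lambda\boxplus\Lambda^c$. The two characters lie in different summands, and self-duality forces $\Lambda^c=\Lambda^\vee$. Now $L^S(s,\Psi_F,\wedge^2)$ is a product of Rankin--Selberg and exterior square $L$-functions. None of them vanishes at $s=1$ (\cite{Sha}), and one is $L^S(s,\Lambda\times\Lambda^\vee)$, so the product has a pole. But $\wedge^2\wedge^2$ is the adjoint representation of $\SL_4$. The product therefore equals $L^S(s,\Pi\times\Pi^\vee)/\zeta^S_F(s)$, which has no pole at $s=1$.
\end{proof}

By \cite{Fra} and strong multiplicity one for isobaric representations, the eigenvalues of $\Pi$ occur in $H^*(Y)$ and $H^*_c(Y)$ only in the cuspidal part of degree $4$. Choose a Hecke operator $\mathbf e$ with coefficients in $\Qb$ which acts as a projector of rank one on each $\sigma_f^K$ occurring in Lemma \ref{two}, and as zero on the rest of the cohomology. We set
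\[M=\mathbf e\,H^4(Y).\]
It is pure, with Hodge numbers $2,2,4,2,2$. It is the motive attached to $L(s-2,\Pi,\wedge^2)$; see \cite{Mor} for the $\ell$-adic side, which we do not use. The space $M_\C$ has the two $\Qb$-structures $M_B$ and $M_{dR}$.

\subsection{Periods}\label{periods}
We use three symmetries.
\begin{itemize}
\item The $\C$-linear involution $F_\infty$ is right translation by $t(-1)_\infty$. It exchanges $\Hc_+$ and $\Hc_-$.
\item The automorphism $c(g)=\bar g$ of the Shimura datum is defined on $Y$ over $\Q$. It maps $\Hc^{p,q}(\Pi)$ to $\Hc^{p,q}(\Pi^\vee)$ and $\Hc_\pm(\Pi)$ to $\Hc_\mp(\Pi^\vee)$.
\item Complex conjugation of forms maps $\Hc^{p,q}(\Pi)$ to $\Hc^{q,p}(\Pi^\vee)$ and $\Hc_\pm(\Pi)$ to $\Hc_\pm(\Pi^\vee)$. Its composite with $F_\infty$ preserves de Rham cohomology over $\Qb$.
\end{itemize}
Put $\langle\omega,\omega'\rangle=(2\pi)^{-4}\operatorname{vol}(K)\int_{Y(\C)}\omega\wedge\overline{\omega'}$, with $\operatorname{vol}(K)$ rational. By Gauss--Bonnet, the volume of $Y(\C)$ for an algebraic invariant metric is $\sim\pi^4$. So on each of the six spaces this pairing is, up to $\Qb^\times$, the Petersson product of the functions $\omega(v)$ and $\omega'(v)$, for $v\ne0$ algebraic in the minimal $K_\infty$-type.

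Call $\omega\in\Hc^{p,q}$ \emph{algebraic} if its class in $\operatorname{gr}^pH^4_{dR}$ is defined over $\Qb$. Let $p\ne2$. The two summands of Lemma \ref{two} are orthogonal and are exchanged by multiplication by $\ep\circ\nu$. Hence the products $\langle\omega,\omega'\rangle$ of algebraic forms in $\Hc^{p,4-p}$ span a line $\Qb\,Q_p$. Using $c$, and then Poincar\'e duality, we get
\begin{equation}\label{dual}
Q_p(\Pi^\vee)\sim Q_p(\Pi),\qquad Q_pQ_{4-p}\sim1 .
\end{equation}

\subsection{Deligne's rational structure}\label{del}
Let $\kappa=\chi(-1)$, and let a superscript $\pm\kappa$ denote an eigenspace of $F_\infty$. As Gauss sums are algebraic, twisting by $\chi$ affects the realisations over $\Qb$ only through the sign of $F_\infty$. The complexified Deligne cohomology of $M\otimes\chi$ in twist $3$ is thus the last term of
\[0\longrightarrow (2\pi i)^3M_B^{-\kappa}\otimes\C\longrightarrow (M_{dR}/\operatorname{Fil}^3)\otimes\C\longrightarrow (M^{2,2})^{\kappa}\longrightarrow0 .\]
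Deligne's line is
\[\mathscr D(M,\chi)=\det(M_{dR}/\operatorname{Fil}^3)\otimes\det\big((2\pi i)^3M_B^{-\kappa}\big)^{-1}\ \subset\ \det(M^{2,2})^\kappa\]
(see \cite{Nek}). We write $\reg$ for Beilinson's regulator with values in $H^{2,2}(\overline Y(\C))$, followed by restriction to $Y$ and by $\mathbf e$. It maps the $\chi$-eigenspace to $(M^{2,2})^\kappa$.

\section{Fourier coefficients of $(2,2)$-forms}\label{fourier}

For $T\in\operatorname{Herm}_2(F)$ let $\varphi_T(g)=\int_{[N]}\varphi(n(X)g)\psi(-\tr TX)\,dX$. For $g=m(a,\lambda)$ put $T[g]=\lambda a^*Ta$. We call $T$ \emph{split} if $-\det T$ is a non-zero norm. The split matrices form one orbit under $\GL_2(F)$, which contains
\[T_0=\mat0{-\delta}\delta0 .\]
Note that $T_0[\iota(a)]=T_0$.

\subsection{The differential equations}
The vectors $b_1=(1,i)^t/\sqrt2$ and $b_2=(1,-i)^t/\sqrt2$ are eigenvectors of $T_0$, with eigenvalues $\sqrt d$ and $-\sqrt d$. The minimal $K_\infty$-type of ${+}{-}{-}{+}$ is $(\Sym^4\otimes\det^{-2})\boxtimes1\subset\bigwedge^4\mathfrak p$. It has the algebraic basis $v_j=b_1^{4-j}b_2^j$, $0\le j\le4$.

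\begin{lemma}\label{arch}
Let $\omega\in\Hc_+$.
\begin{enumerate}
\item If $T$ is definite, then $\omega(v_j)_T=0$ for all $j$.
\item There is a holomorphic cusp form $f_\omega$ of weight $4$ such that, for $\lambda>0$ and $a\in\SL_2(\R)$,
\[\omega(v_0)_{T_0}\big(t(\lambda)\iota(a)\big)=\lambda^3e^{-4\pi\sqrt d\,\lambda}\,(f_\omega|_4a)(i).\]
The functions $\omega(v_j)_{T_0}$ with $j\ne0$ vanish at these points.
\item If $f_\omega=0$, then all $\omega(v_j)_{T_0}$ vanish on the identity component of $G(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof matrices are written in the basis $b_1,b_2$, with matrix units $E_{ab}$. The first factor of $K_\infty$ acts on the discrete series through twists of $\Sym^n$ with $n\ge4$. So the $\Sym^3$-part of $\mathfrak p_\pm\otimes\Sym^4$ maps to zero in it:
\[p_-(E_{a1})v_j+p_-(E_{a2})v_{j+1}=0,\qquad p_+(E_{2a})v_j-p_+(E_{1a})v_{j+1}=0\qquad(0\le j\le3).\]
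With $h(A)=\diag(A,-A)$ we have
\[2p_\pm(A)=h(A)\pm\big(2i\mat0A00+k_+(A)-k_-(A)\big).\]
Let $\Phi_j=\omega(v_j)_T$ and $h_{ab}=h(E_{ab})$. At a point $g$ of the Siegel Levi subgroup, $\mat0A00$ acts on $\Phi_j$ by $2\pi i\tr(T[g]A)$. On the locus $\Sigma$ where $T[g]=\diag(\mu_1,\mu_2)$ with $\mu_1>\mu_2$, the relations become
\begin{align}
(h_{11}+4\pi\mu_1-3)\Phi_j+h_{12}\Phi_{j+1}&=0,&(h_{22}-4\pi\mu_2-3)\Phi_j-h_{12}\Phi_{j+1}&=0,\label{e1}\\
h_{21}\Phi_j+(h_{22}+4\pi\mu_2-3)\Phi_{j+1}&=0,&h_{21}\Phi_j-(h_{11}-4\pi\mu_1-3)\Phi_{j+1}&=0.\label{e2}
\end{align}
Along the orbits of the diagonal torus, $h_{ii}=2\mu_i\,\partial/\partial\mu_i$.

Add the equations \eqref{e1} and subtract the equations \eqref{e2}. The operator $h_{11}+h_{22}-6$ then acts by $-4\pi(\mu_1-\mu_2)$ on $\Phi_0,\dots,\Phi_3$ and by $4\pi(\mu_1-\mu_2)$ on $\Phi_1,\dots,\Phi_4$. Thus $\Phi_1=\Phi_2=\Phi_3=0$ on $\Sigma$. Also $\Phi_4=0$ on $\Sigma$, because cusp forms are bounded.

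Put $r=(\mu_1+\mu_2)/(\mu_1-\mu_2)$. The vector $h_{12}-r(k_++k_-)(E_{12})$ fixes $T[g]$, so it kills $\Phi_1$. Hence $h_{12}\Phi_1=r\Phi_0$. Solving \eqref{e1} for $j=0$ gives, on each orbit of the positive diagonal torus in $\Sigma$,
\[\Phi_0=C\,\frac{(\mu_1\mu_2)^2}{\mu_1-\mu_2}\,e^{-2\pi(\mu_1-\mu_2)} .\]

The translates of $\Sigma$ by $\mathrm U(2)$ are dense in the Levi subgroup. If $T$ is definite, we may let $\mu_1\to\mu_2$, and boundedness gives $C=0$. This proves (1). If $T=T_0$, every orbit meets $\mu_1=-\mu_2$, which gives (3) and the dependence on $\lambda$ in (2).

Finally, $\Phi_0\circ\iota$ has weight $4$ under $\SO(2)$, and by \eqref{e2} it is killed by the lowering operator $h_{21}$. It is bounded and invariant under a congruence subgroup, so it comes from a cusp form.
\end{proof}

\subsection{Non-vanishing}
Being split is a condition on $T$ at infinitely many places. We impose it at finitely many by a local argument, and at the others by multiplicity one for $\mathrm U(1,1)$.

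\begin{proposition}\label{nonvan}
The map $\omega\mapsto f_\omega$ is non-zero on each irreducible summand of $\Hc_+$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the corresponding cuspidal representation of $G$. The group $\iota(\GL_2(\Q))$ meets both components of $G(\R)$. So by Lemma \ref{arch}(3) it suffices to find a split $T$ and $\varphi\in\sigma$ with $\varphi_T\ne0$. Fix a Hecke character $\mu_0$ of $F$ extending $\ep$, and a finite set $S\ni2$ of primes outside which $F$, $\mu_0$ and $\sigma$ are unramified.

\emph{Step 1: the primes in $S$.} Let $R$ be the unipotent radical of the stabiliser of $Fe_1$. It is a Heisenberg group with centre $N_1$, and its characters are
\[\psi_w(g)=\psi\big(\operatorname{Tr}_{F/\Q}(w_1g_{12}+w_2g_{14})\big),\qquad w=(w_1,w_2).\]
Since $\sigma_p$ is generic, it has non-zero $\psi_w$-coinvariants for $w=(1,0)$. Conjugating by $U_2$, the same holds for $w=(0,1)$. Hence $\sigma_p$ has non-zero $(N,T)$-coinvariants for some $T=\mat011*$, which is split. The split matrices form an open set. Convolution along $N$ therefore gives a vector $\varphi_p\neq0$ which dies in the $(N,T)$-coinvariants for every $T$ that is not split.

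Let $\varphi$ have these components in $S$, be spherical outside $S$, and be $v_0$ at infinity. By weak approximation, $\varphi_T(g)\ne0$ for some $T$ and some $g$ with $g_p=1$ for $p\in S$. Then $T$ is split at $S$, and by Lemma \ref{arch}(1) also at infinity.

\emph{Step 2: the inert primes outside $S$.} In this step $p$ denotes such a prime. We may take $g_p$ in the Siegel Levi subgroup, and then $T[g_p]$ is integral. Choose $g_p$ with $\varphi_T(g)\ne0$ and $\operatorname{ord}_p\det T[g_p]$ minimal.

We claim that $p\nmid T[g_p]$. Otherwise, evaluate at $g\,t(p)^{-1}$ the eigenvalue equation for the Hecke operator of $t(p)$. The cosets of the elements $n(X)t(p)$ contribute $p^4\varphi_T(g)$. All other terms in the equation have a determinant of smaller valuation, so they vanish. This is a contradiction.

Translating on the left by $t(\Q^\times)$, we may assume that $g_p=m(a_p,1)$ for all these $p$. The Hermitian lattice $a_p\mathcal O_{F,p}^2$ is integral and primitive for $T$, so it represents $1$. The quadric $x^*Tx=1$ has a rational point and is a torsor under $\mathrm{SU}(T)$, which is not compact at infinity. By strong approximation it has a rational point lying in all these lattices. Taking this point as first basis vector, we arrange that
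\[T=\diag(1,b),\qquad g_p\in U_2(\Q_p)\quad\text{for all inert }p\notin S .\]
Here $-b$ is a local norm at all other places. We absorb the other components of $g$ in $\varphi$.

\emph{Step 3: descent to $U_2$.} For $\phi\in\mathcal S(\A_F)$, let $\theta_\phi$ be the theta function on $R\rtimes U_2$ attached to $\psi$ and $\mu_0$. Put $\varphi_\phi(h)=\int_{[R]}\varphi(xh)\overline{\theta_\phi(xh)}\,dx$ for $h\in U_2(\A)$. Unfolding $\theta_\phi$ shows that the $b'$-th Fourier coefficient of $\varphi_\phi$ along $N_2$ is
\begin{equation}\label{fj}
\int_{\A_F}\varphi_{\diag(1,b')}\Big(m\big(\mat1x01,1\big)h\Big)\,\overline{(h\phi)(x)}\,dx .
\end{equation}
The function $\varphi_{\diag(1,0)}$ is a sum of a constant term and of Whittaker coefficients. It vanishes, because $\sigma$ is cuspidal and $\sigma_\infty$ is not generic. So $\varphi_\phi$ is a cusp form.

By Step 2, \eqref{fj} is non-zero for $b'=b$ and some $\phi$. At an inert $p\notin S$ we may average $\phi$ over $R(\Z_p)$, which makes it spherical. So the closed span of the Fourier--Jacobi coefficients of $\sigma$ contains a cuspidal representation $\tau$ of $U_2$ which has non-zero $b$-th coefficient and is spherical at every inert $p\notin S$.

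Conjugating $\tau$ by a rational diagonal similitude gives a cuspidal representation $\tau'$ with non-zero $(-1)$-th coefficient. Where $-b$ is a local norm, the conjugation is inner and $\tau'_v\simeq\tau_v$. At any other place, $\tau_v$ is spherical and infinite-dimensional, hence generic for the unramified character $\psi_v^{-1}$. Then $\tau_v$ and $\tau'_v$ are members of one $L$-packet which are generic for the same character, so they are again isomorphic. By multiplicity one, $\tau=\tau'$. Now \eqref{fj} shows that the coefficient of $\sigma$ at $\diag(1,-1)$ is non-zero.
\end{proof}

\subsection{Arithmetic forms}
Let $\ell(\omega)$ be the coefficient of $e^{2\pi iz}$ in $f_\omega$. By Proposition \ref{nonvan} and translation by $\iota(\GL_2(\Q))$, the functional $\ell$ is non-zero on each summand of $\Hc_+$. Put
\[W_\varphi(g)=\int_{[\mathbf G_a]}\varphi_{T_0}\big(\iota\mat1x01g\big)\psi(-x)\,dx,\qquad B_{\varphi,w}(g)=\int_{[R]}\varphi(xg)\psi_w(x)^{-1}dx .\]
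Let $w_0=(\frac12,\delta)$ and $B_\varphi=B_{\varphi,w_0}$. The characters of $[R]$ which agree with the one defining $W$ on their common domain are those with $w\in(\frac12+\Q\delta,\delta)$. They form the orbit of $w_0$ under $N_2(\Q)$. Hence
\begin{equation}\label{WB}
W_\varphi(g)=\int_{N_2(\A)}B_\varphi(ng)\,dn .
\end{equation}

\begin{definition}
A form $\omega\in\Hc_+$ is \emph{arithmetic} if $f_{g\omega}$ has algebraic Fourier coefficients for every $g\in G(\Af)$. We denote by $\Fc_+$ the space of arithmetic forms, and put $\Fc=\Fc_+\oplus F_\infty\Fc_+$.
\end{definition}

\begin{lemma}\label{stable}
The map $\Fc\otimes_{\Qb}\C\to\Hc^{2,2}$ is injective. The spaces $\Fc$ for $\Pi$ and $\Pi^\vee$ are respected by $G(\Af)$, by multiplication by $\ep\circ\nu$, by $c$ and by complex conjugation.
\end{lemma}

\begin{proof}
The map $\omega\mapsto(f_{g\omega})_g$ is injective by Proposition \ref{nonvan}, which gives the first claim. Stability under $G(\Af)$ and $\ep\circ\nu$ is clear.

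The automorphism $g\mapsto t(-1)\bar g\,t(-1)$ fixes $t$, $\iota$ and the character of $N$ attached to $T_0$. It multiplies $v_0$ by an algebraic number, so it respects $\Fc_+$. On forms it is the composite of $c$, $F_\infty$ and $t(-1)_f$. This settles the case of $c$.

The element $\gamma=m(\diag(-1,1),1)$ of $U(\Q)\cap K_\infty$ sends $T_0$ to $-T_0$ and $v_0$ to a multiple of its complex conjugate. Hence $f_{\bar\omega}(z)\sim\overline{f_{\gamma_f\omega}(-\bar z)}$, which settles the case of complex conjugation.
\end{proof}

\section{A period relation}\label{thetasec}

\subsection{The theta correspondence}
Give $V=F^4$ the Hermitian form $(x,y)=-\delta x^*Jy$. Its unitary group is a second copy of $U$. The Weil representation of $U\times U$ with trivial splitting characters acts on $\mathcal S(V(\A)^2)$. The first copy acts by
\[m(a,1)\phi(x)=|\det a|_F^2\,\phi(xa),\qquad n(X)\phi(x)=\psi\big(\tr (x,x)X\big)\phi(x),\]
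and the second by $\phi(h^{-1}x)$. For a character $\xi$ of $[\mathrm U(1)]$ put
\[\theta_\phi(g,h)=\xi(\det g/\det h)\sum_{x\in V^2}(g\phi)(h^{-1}x),\qquad \theta(\phi,\varphi')(g)=\int_{[U]}\theta_\phi(g,h)\varphi'(h)\,dh .\]
This transform and its adjoint preserve Satake parameters. A representation with base change $\Pi$ is tempered, so it does not lift to smaller groups in the Witt tower. Its lift is therefore zero, or irreducible and cuspidal.

\begin{lemma}\label{lift}
There are a character $\xi$ of finite order and cuspidal representations $\rho,\rho'$ of $U$ with base change $\Pi$ such that $\rho_\infty={+}{-}{-}{+}$, both $\rho_f$ and $\rho'$ are generic, and $\theta(\rho')=\rho$.
\end{lemma}

\begin{proof}
Since $\ell\ne0$, formula \eqref{WB} shows that $B$ is non-zero on some such $\rho$. The vector $w_0$ is anisotropic, so its stabiliser in $U_2$ is $\mathrm U(1)$. Expanding $B$ along the compact group $[\mathrm U(1)]$, we find $\xi$ such that $\rho$ has a non-zero Bessel period for $\xi$. The Whittaker coefficients of the lift $\rho'$ of $\rho$ under the adjoint transform are computed in \cite[\S3]{FM}: non-vanishing of this Bessel period implies that $\rho'$ is globally generic. By adjunction and multiplicity one, $\theta(\rho')=\rho$.

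Write $\xi_\infty(z)=z^k$. By \cite{Pau}, the signs of $\rho'_\infty$ are obtained from those of $\rho_\infty$ by changing the signs of the entries smaller than $k$, up to a change of all four. The result alternates only if $k=0$.
\end{proof}

\subsection{Lifts of algebraic classes}
In this subsection $E_{ab}$ refers to the standard basis. Let
\[v^\circ=p_+(E_{11})\wedge p_+(E_{12})\wedge p_+(E_{21})\wedge p_-(E_{22}).\]
The minimal $K_\infty$-type of ${+}{-}{+}{-}$ has highest weight $(2,0;0,-2)$. Its vectors fixed by $K_\infty\cap U_2(\R)$ are the multiples of $v^\circ$, which has weight $4$ under the first $\SO(2)\subset H(\R)$. For ${-}{+}{-}{+}$ the corresponding line has weight $-4$.

\begin{lemma}\label{restrict}
Let $\eta\in\Hc^{3,1}$ be algebraic. There is a modular form $f$ of weight $4$ with algebraic Fourier coefficients such that
\[\int_{[\SL_2]}\eta(v^\circ)\big((a,h)\big)\,dh=\pi^2\,(f|_4a)(i)\qquad(a\in\SL_2(\R)).\]
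\end{lemma}

\begin{proof}
Let $D=\overline Y\smallsetminus Y$. The map $H^4_c\to H^4$ is an isomorphism on the $\Pi$-part, so $\eta$ defines a class over $\Qb$ in $H^1(\overline Y,\Omega^3(\log D)(-D))$.

Let $C_1\times C_2$ be a product of modular curves mapping to $Y$ by $(z_1,z_2)\mapsto\diag(z_1,z_2)$. Taking the coefficient of $dz_{11}\,dz_{12}\,dz_{21}$ and multiplying it by $dz_1^2\,dz_2$ is a morphism of homogeneous bundles
\[\Omega^3_Y|_{C_1\times C_2}\longrightarrow(\Omega^1_{C_1})^{\otimes2}\boxtimes\Omega^1_{C_2},\]
defined over $\Qb$. The cohomology of subcanonical extensions is functorial over $\Qb$ and is computed by rapidly decreasing Dolbeault forms (\cite{Ha1}, \cite[\S2]{BCLR}). So we may pull back the class of $\eta$, apply this morphism, and apply the trace $(2\pi i)^{-1}\int$ on $H^1(\overline C_2,\Omega^1)$. The result is a quadratic differential $f(z_1)(2\pi i\,dz_1)^2$ defined over $\Qb$.

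Thus $f$ has algebraic coefficients, and the integral of the component of $\eta$ over $C_2$ is $(2\pi i)^3f$. It remains to divide by the hyperbolic area of $C_2$, which is $\sim\pi$.
\end{proof}

Call $\phi=\phi_\infty\otimes\phi_f$ \emph{algebraic} if $\phi_f$ has algebraic values and
\[\phi_\infty(x)=p(\sqrt\pi\,x)\,e^{-2\pi\sqrt d\,\tr x^*x},\]
where $p$ is a polynomial in $x,\bar x$ over $\Qb$. The span of these functions is stable under the finite adelic groups and the Lie algebras over $\Qb$.

\begin{proposition}\label{arith}
The representation $\rho'_\infty$ has type $(3,1)$. There are algebraic $\phi$, $\eta\in\Hc^{3,1}$ and $v\in\bigwedge^4\mathfrak p$, with $\eta(v)|_U\in\rho'$, and a non-zero arithmetic form $\omega$ such that
\[\theta(\phi,\eta(v))=\pi\cdot\omega(v_0)|_U .\]
Both $\eta$ and $\omega$ may be taken to be supported on $G^1$.
\end{proposition}

\begin{proof}
The minimal $K_\infty$-types of $\rho_\infty$ and $\rho'_\infty$ correspond in the joint harmonics, in degree $4$ (\cite{How}, \cite{Pau}). So there are algebraic $\phi,\eta,v$, with $\deg p=4$, such that $\theta(\phi,\eta(v))$ is a non-zero vector of type $v_0$ in $\rho$. Write it as $\omega'(v_0)|_U$, with $\omega'\in\Hc_+$ supported on $G^1$. We compute $f_{\omega'}$.

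The pair $x_0=(e_1,e_3)\in V^2$ has Gram matrix $T_0$ and stabiliser $U_2$. By Witt's theorem, $h\mapsto h^{-1}x_0$ identifies $U_2\backslash U$ with $\Omega=\{x:(x,x)=T_0\}$. Moreover $x_0a=(a,1)x_0$ for $a\in\SL_2$. Put
\[P(h)=\int_{[U_2]}\xi(\det h'h)^{-1}\,\eta(v)(h'h)\,dh'.\]
Since $t(\lambda)\equiv m(\sqrt\lambda,1)$ modulo the centre, unfolding gives
\begin{equation}\label{unf}
\omega'(v_0)_{T_0}\big(t(\lambda)\iota(a)\big)=\lambda^4\int_{U_2(\A)\backslash U(\A)}\phi_\infty(\sqrt\lambda\,h_\infty^{-1}x_0)\,\phi_f(h_f^{-1}x_0)\,P\big((a,1)h\big)\,dh .
\end{equation}

The measure is the Tamagawa measure of an invariant gauge form on $\Omega$. For almost all $p$, the volume of $\Omega(\Z_p)$ is $(1-\ep(p)p^{-3})(1-p^{-4})$. As $L(3,\ep)\zeta(4)\sim\pi^7$, the integral over the finite places is $\pi^{-7}$ times a finite sum over points $h_j\in U(\Af)$, with algebraic weights.

By Lemma \ref{arch} we can recover $f_{\omega'}$ from the behaviour of \eqref{unf} as $\lambda\to\infty$. After an algebraic change of coordinates, $\Omega(\R)$ is the set of $(\alpha_1,\alpha_2,\beta_1,\beta_2)\in(\C^2)^4$ with
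\[|\alpha_1|^2-|\beta_1|^2=1,\qquad|\alpha_2|^2-|\beta_2|^2=-1,\qquad\alpha_1^*\alpha_2=\beta_1^*\beta_2 .\]
On it, $\tr x^*x=2+2|\beta_1|^2+2|\alpha_2|^2$. The minimum is attained on $K_\infty x_0=S^3\times S^3$, of volume $\sim\pi^4$. It is non-degenerate in the six normal directions, and the Gaussian integral in those directions is $\sim\lambda^{-3}$. The leading term of $p(\sqrt{\pi\lambda}\,x)$ is $(\pi\lambda)^2p_4(x)$, where $p_4$ is the part of degree $4$. As $P$ is bounded and continuous, Laplace's method gives
\[(f_{\omega'}|_4a)(i)=\pi^{-7}\cdot\pi^4\cdot\pi^2\sum_jc_j\int_{K_\infty}p_4(k^{-1}x_0)\,P\big((a,1)kh_j\big)\,dk,\qquad c_j\in\Qb ,\]
where $dk$ has mass one. The same formula holds for $g\omega'$ with $g\in U(\Af)$, after changing $\phi_f$.

Only the part of $kv$ fixed by $K_\infty\cap U_2(\R)$ contributes to $P$. If $\rho'_\infty$ had type $(1,3)$, the right side would have weight $-4$, and all these $f_{g\omega'}$ would vanish. If it has type $(3,1)$, then $P((a,1)kh_j)$ is a finite $\Qb$-linear combination of integrals as in Lemma \ref{restrict}, times an algebraic matrix coefficient in $k$. In that case $f_{g\omega'}/\pi$ has algebraic coefficients.

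Finally let $g\in G(\Af)$. If $\ep(\nu(g))=-1$, then $f_{g\omega'}=0$. Otherwise $g\in\iota(\gamma)_fZ(\Af)U(\Af)$ for some $\gamma\in\GL_2(\Q)^+$, and $f_{g\omega'}$ is a translate by $\gamma^{-1}$ of a form already considered. Since $\omega'\ne0$, Proposition \ref{nonvan} excludes the type $(1,3)$, and $\omega=\omega'/\pi$ is arithmetic.
\end{proof}

\subsection{The Petersson norm}
Write $h\in U(\R)$ as $ka k'$, where $k,k'\in K_\infty$ and $a$ has eigenvalues $e^{\pm t_1},e^{\pm t_2}$, and put $x_i=\cosh^2t_i$. We fix the Haar measure $dh=(x_1-x_2)^2\,dx_1\,dx_2\,dk\,dk'$.

\begin{proposition}\label{zeta}
Let $\phi_\infty$ be algebraic. Let $v\ne0$ be an algebraic vector in the minimal $K_\infty$-type of ${+}{-}{+}{-}$, and put $\mathsf c(h)=\langle hv,v\rangle/\langle v,v\rangle$. Then
\[Z_\infty=\int_{U(\R)}\langle h\phi_\infty,\phi_\infty\rangle\,\mathsf c(h)\,dh\]
is an algebraic number.
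\end{proposition}

The proof is given in Appendix \ref{app}.

\begin{theorem}\label{period}
We have $\Fc\otimes_{\Qb}\C=\Hc^{2,2}$, and the products $\langle\omega,\omega'\rangle$ with $\omega,\omega'\in\Fc$ span the line $\Qb\cdot\pi^{-10}Q_3Q_4$.
\end{theorem}

\begin{proof}
Take $\phi,\eta,v,\omega$ from Proposition \ref{arith}. By Lemmas \ref{two} and \ref{stable}, the existence of $\omega$ proves the first claim, and it suffices to compute $\langle\omega,\omega\rangle$.

We may assume that the data are factorisable. The Rallis inner product formula in equal rank (\cite[\S10]{Yam}, \cite[\S11]{GQT}) gives
\begin{equation}\label{ral}
\pi^2\langle\omega,\omega\rangle\sim Z_\infty Z_f\,Q_3,\qquad
Z_f=C\,\frac{L^S(\frac12,\Pi\otimes\xi_F^{-1})}{L^S(1,\ep)\zeta^S(2)L^S(3,\ep)\zeta^S(4)}\prod_{p\in S}Z_p .
\end{equation}
Here $\xi_F(z)=\xi(z/\bar z)$, the convergent integrals $Z_p$ are defined like $Z_\infty$, and $C$ compares the global measure with the product of the local ones. The left side is non-zero, so $Z_\infty\in\Qb^\times$ and $Z_f\ne0$.

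To evaluate $Z_f$ we use a second lift with the same finite data. Signatures $(2,2)$ and $(4,0)$ have the same discriminant. So the skew-Hermitian space defining the first copy of $U$ can be replaced by a definite one which is isomorphic to it at all finite places. Let $U^{\rm def}$ be its unitary group.

We keep $\xi$ and $\phi_f$, transported by a partial Fourier transform, and take the Gaussian at infinity. For the right sign of the definite form, the complex conjugate of the new kernel $\theta^{\rm def}(g,\cdot)$ is a holomorphic theta series of weight $4$ with algebraic Fourier coefficients.

Let $\varphi''$ be the holomorphic cusp form in $({+}{+}{-}{-})\otimes\rho'_f$ with the same finite component as $\eta(v)$, scaled to have algebraic Fourier coefficients. By the $q$-expansion principle, $(2\pi i)^4\varphi''$ corresponds to an algebraic $(4,0)$-form. Hence $\langle\varphi'',\varphi''\rangle\sim\pi^{-8}Q_4$.

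The projection of holomorphic forms onto the $\rho'_f$-part is a Hecke operator over $\Qb$. So the lift of $\varphi''$ to $U^{\rm def}$ is a function on a finite set with values in $\Qb\langle\varphi'',\varphi''\rangle$, and its squared norm lies in $\Qb\langle\varphi'',\varphi''\rangle^2$. By the Rallis formula, this squared norm is also $\sim Z_\infty^{\rm def}Z_f\langle\varphi'',\varphi''\rangle$. Both matrix coefficients in $Z_\infty^{\rm def}$ have absolute value $(x_1x_2)^{-2}$, and
\[Z_\infty^{\rm def}\sim\int_1^\infty\!\!\int_1^\infty(x_1x_2)^{-4}(x_1-x_2)^2\,dx_1\,dx_2\in\Q^\times .\]
Thus $Z_f\sim\pi^{-8}Q_4$, and \eqref{ral} gives the result.
\end{proof}

\section{Motivic classes for $\GU(2,2)$}\label{classes}

\subsection{The classes}\label{units}
Let $I(\chi)$ be the space of smooth functions $\beta:\GL_2(\Af)\to\Qb$ with
\[\beta\big(\mat a*0{a'}g\big)=\chi(a/a')\,|a/a'|\,\beta(g).\]
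Let $I^0(\chi)$ be the subspace on which $\int_{\SL_2(\widehat\Z)}\beta(kg)\,dk=0$ for all $g$. It is all of $I(\chi)$ if $\chi^2\ne1$.

Extend $\beta$ to a flat section $\beta_s$ on $\GL_2(\A)$ for the character $\chi(a/a')|a/a'|^s$, right invariant under $\SO(2)$. Let $E(\beta,s)$ be its Eisenstein series. For $\beta\in I^0(\chi)$ it is holomorphic at $s=1$. By the Manin--Drinfeld theorem and Kronecker's limit formula, there is an equivariant map $\beta\mapsto u_\beta$ to modular units with coefficients in $\Qb$ such that
\[\log|u_\beta|=-2\pi E(\beta,1)\]
(\cite{Bei}). The unit $u_\beta$ is defined over $\Q(\mu_m)$, and the automorphism $\zeta\mapsto\zeta^b$ acts on it by $\chi(b)$. To see that the character is $\chi$ rather than $\chi^{-1}$, note that the coefficients of $E(\beta,1)$ away from the level are proportional to $\sum_{ab=n}\chi^{-1}(a)\chi(b)/b$. These are the coefficients of $\sum_{a,j}\chi^{-1}(aj)\log(1-\zeta^jq^a)$, up to a constant.

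For $g\in G(\Af)$ and a small level $K'\subset H(\Af)\cap gKg^{-1}$, there is a finite morphism $Y_H\to Y$ from the Shimura surface of $H$. We regard $u_\beta$ as a unit on $Y_H$ through the first projection.

\begin{definition}
Let $z(\beta,g)\in H^5_{\mathcal M}(Y_{\Q(\mu_m)},\Q(3))\otimes\Qb$ be $\operatorname{vol}(K')$ times the push-forward of $u_\beta$. Let $\mathscr Z_\chi$ be the span of these classes.
\end{definition}

The space $\mathscr Z_\chi$ is stable under Hecke operators, which act on the variable $g$.

\begin{proposition}\label{extend}
Every $z\in\mathbf e\mathscr Z_\chi$ is the restriction of a class on $\overline Y_{\Q(\mu_m)}$ in the $\chi$-eigenspace.
\end{proposition}

\begin{proof}
We may work over $\Qb$ and project to the eigenspace afterwards. By localisation, we must show that the boundary $\partial z\in\mathrm{CH}_1(D)\otimes\Qb$ vanishes, where $D=\overline Y\smallsetminus Y$. Since $\mathbf e$ kills $H^5(Y(\C))$, the class of $\partial z$ in $H_2(D)$ is zero.

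Let $D_0\subset D$ be the part over the zero-dimensional cusps. It is stratified by tori. Its complement $A$ is a union of abelian schemes over modular curves $C$, each isogenous to the fibre square of the universal elliptic curve. The boundary of $Y_H$ has no abelian part, so the closure of its image meets $A$ in torsion multisections (\cite{Pin}).

Multiplication by an integer induces a bijection on the rational Chow groups of $A$ (\cite{DM}). So a torsion multisection is equivalent to a multiple of the zero section. Pushing forward to the Baily--Borel boundary, we see that the zero sections have coefficient zero in $\partial z$. Hence $\partial z$ comes from some $y\in\mathrm{CH}_1(D_0)\otimes\Qb$. By \cite{Tot}, the cycle class map identifies this group with $W_{-2}H_2(D_0)$.

By strictness, the class of $y$ is the boundary of an element of $W_4H^3(A)$, and $W_3H^3(A)$ has zero boundary. On each component, $H^3(A)=H^1(C,\Sym^2\oplus\Q(-1)^3)$, and $H^1(C,\Sym^2)$ has weights $3$ and $6$. By Manin--Drinfeld, $\operatorname{gr}^W_4H^3(A)$ is therefore spanned by products of modular units and divisor classes. These lie in $H^3_{\mathcal M}(A,\Q(2))$. So $y$ is the boundary of a motivic class on $A$, and its image in $\mathrm{CH}_1(D)\otimes\Qb$ is zero.
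\end{proof}

The regulator of $z(\beta,g)$ is represented by the tempered current obtained by pushing forward $\log|u_\beta|$. By \cite[\S2]{BCLR}, it can be evaluated on closed rapidly decreasing $(2,2)$-forms. For a harmonic cusp form $\omega$ of level $K$ this gives
\begin{equation}\label{current}
\int_{Y(\C)}\reg\big(\mathbf ez(\beta,g)\big)\wedge\omega\ \sim\ (2\pi i)^2\int_{Y_H(\C)}\log|u_\beta|\cdot g\,{}^t\mathbf e\,\omega .
\end{equation}

\subsection{The regulator integral}

\begin{theorem}\label{integral}
Assume \eqref{H}, and let $\sigma$ give a summand of $\Hc_+$. Then $L^S(s,\sigma\otimes\chi)$ is holomorphic and non-zero at $s=1$. As $\omega$ runs through the arithmetic forms in $\sigma$ and $\beta$ through $I^0(\chi)$, the integrals $\int_{Y_H(\C)}\log|u_\beta|\cdot\omega$ span the line $\Qb\cdot\pi^{-6}L^S(1,\sigma\otimes\chi)$.
\end{theorem}

\begin{proof}
The restriction of $\omega$ to $Y_H$ is $\varphi=\omega(v_H)$ times an algebraic multiple of the hyperbolic volume form, where
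\[v_H=p_+(E_{11})\wedge p_+(E_{22})\wedge p_-(E_{11})\wedge p_-(E_{22}).\]
The projection of $v_H$ to the minimal $K_\infty$-type is $\sim(b_1^2-b_2^2)^2$, so its $v_0$-coordinate is non-zero. The integral in the theorem is $\sim\pi Z(1)$, where
\[Z(s)=\int_{\A^\times H(\Q)\backslash H(\A)}\varphi(h)\,E(\beta,s)(h_1)\,dh .\]
Here the measure is built from $dx\,dy/y^2$ on each half plane, and compact groups have rational volume.

\emph{Unfolding.} Let $\operatorname{Re}s$ be large. The rapid decay of $\varphi$ then justifies the following steps. Unfold $E$, integrate over $[N_1]$, and expand the result as $\sum_{w\in F^2}B_{\varphi,w}$.

If $w_1,w_2$ are linearly dependent over $\Q$, then $w$ is conjugate to $(w_1',0)$. In that case $B_{\varphi,w}$ is a sum of constant terms and Whittaker coefficients, so it vanishes. The other $w$ are permuted simply transitively by the rational points of
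\[L=\{(\diag(\det h,1),h)\}\simeq\GL_2 .\]
With \eqref{WB} we obtain
\begin{equation}\label{unfolded}
Z(s)=\int_{\A^\times N_1(\A)\backslash H(\A)}B_\varphi(h)\beta_s(h_1)\,dh=\int_{\A^\times N_1N_2(\A)\backslash H(\A)}W_\varphi(h)\beta_s(h_1)\,dh .
\end{equation}
The torus of $H/\mathbf G_m$ consists of the elements $t(\lambda)\iota(\diag(a,1))$. On it, $\beta_s$ times the inverse modulus character equals $\chi(\lambda a)|\lambda|^{s-2}|a|^s$.

\emph{The archimedean place.} By $K_\infty$-invariance we may take $\lambda>0$. Only $a>0$ contributes, because $f_\omega$ is holomorphic. By Lemma \ref{arch}, the archimedean factor is an algebraic multiple of
\[Z_\R(s)=\int_0^\infty\lambda^{s+1}e^{-4\pi\sqrt d\lambda}\,d^\times\lambda\int_0^\infty a^{s+2}e^{-2\pi a}\,d^\times a=\frac{\Gamma(s+1)\,\Gamma(s+2)}{(4\pi\sqrt d)^{s+1}(2\pi)^{s+2}} .\]
In particular $Z_\R(1)\sim\pi^{-5}$.

\emph{The unramified primes.} Let $S$ contain the primes dividing $2dm$ and those where the data are ramified. For $\lambda\in\Af^\times$ and $k\in H(\widehat\Z)$, consider the cusp form on $\mathrm{PGL}_2$ obtained by restricting the $T_0$-coefficient of $t(\lambda)k\omega$ along $\iota$. Since $t$ commutes with $\iota$, these forms lie in one finite-dimensional space of forms of weight $4$. We decompose it according to cuspidal representations $\tau$.

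We use Sugano's formula for $\SO_6\supset\SO_3$ (\cite{Sug}). If $p\notin S$, $v\in\sigma_p$ is spherical and $\Lambda:(\sigma_p)_{N,T_0}\to\tau_p$ is $\mathrm{PGL}_2(\Q_p)$-equivariant, then
\[\sum_{k\ge0}\Lambda\big(t(p^k)v\big)\,p^{-k(s-2)}=\frac{L(s,\sigma_p)}{L(s+\frac12,\tau_p)\,\zeta_p(2s)}\,\Lambda(v).\]
With $p^{-s}$ replaced by $\chi(p)p^{-s}$, this is the integral over $\lambda$. The integral over $a$ is Hecke's, and gives $L(s+\frac12,\tau_p\otimes\chi_p)$. So the dependence on $\tau$ cancels, and
\begin{equation}\label{euler}
Z(s)\sim Z_\R(s)\,\frac{L^S(s,\sigma\otimes\chi)}{L^S(2s,\chi^2)}\,Z_S(s),\qquad Z_S(s)=\int_{(\mathbf G_mN_1N_2\backslash H)(\Q_S)}\ell(h\omega)\beta_s(h_1)\,dh .
\end{equation}
Note that $L^S(2,\chi^2)\sim\pi^2$.

\emph{Algebraicity at $S$.} Expand the forms of weight $4$ above in a basis with algebraic Fourier coefficients. As $\omega$ is arithmetic, the coordinates are algebraic. They vanish for large $|\lambda|_p$. For small $|\lambda|_p$ they are governed by the Jacquet module $(\sigma_p)_N$, whose exponents have absolute value at most $|\lambda|_p^2$ by temperedness. So the integral over $\lambda$ converges for $\operatorname{Re}s>0$ to a rational function over $\Qb$ in the $p^{-s}$. The same is true for the Hecke integrals of the basis. Hence $Z_S(s)$ converges absolutely at $s=1$, and $Z_S(1)\in\Qb$.

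\emph{Non-vanishing at $S$.} By Theorem \ref{period} there is an arithmetic $\omega_0$ in $\sigma$ with $\ell(\omega_0)\ne0$. Let $K_1\subset L(\Q_S)$ be a small open compact subgroup fixing $\omega_0$. The $S$-component of the integrand in \eqref{WB} for $\omega_0$ is supported in an open compact subgroup $C\subset N_2(\Q_S)$.

Let $\mathbf 1$ be the characteristic function of the open compact set $w_0CK_1$ of characters of $R(\Q_S)$. Convolving $\omega_0$ along $R(\Q_S)$ with a lift of the Fourier transform of $\mathbf 1$, we get an arithmetic form $\omega$ with
\[B_{\omega(v_H)}(hg)=\mathbf 1(w_0h)\,B_{\omega_0(v_H)}(hg)\qquad\big(h\in L(\Q_S),\ g\in G(\A^S)\big).\]
Let $\beta$ be supported, at $S$, in a small neighbourhood of the Borel subgroup. In the first integral of \eqref{unfolded}, the integration at $S$ then reduces to one over $N_2(\Q_S)$. So $Z_S(s)$ is a constant $\sim\ell(\omega_0)$. If $\chi^2\ne1$, this $\beta$ lies in $I^0(\chi)$.

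Suppose that $\chi^2=1$. By \eqref{H} and strong multiplicity one, there is a split prime $q\notin S$ with $\Pi_q^\vee\not\simeq\Pi_q\otimes\chi_q$. Let the data at $q$ vary. Then $Z_{S\cup\{q\}}(1)$ is an $H(\Q_q)$-invariant pairing on $I(\chi_q)\times\sigma_q$, which is non-zero on the spherical vectors.

If it vanished on $I^0(\chi_q)\times\sigma_q$, it would give an $\SO_4$-invariant functional on $\sigma_q\otimes\chi_q\circ\nu$. The space $\SO_4\backslash\SO_6$ is a closed subset of the set of pairs of vectors in the quadratic space. So the spherical constituent of this representation would occur in the theta correspondence with $\mathrm{Sp}_4$, and by \cite{Kud} its Satake parameter would have the eigenvalue $1$. The Satake parameters $\alpha_i$ of $\Pi$ at a place over $q$ have product $1$. After renumbering we would get $\alpha_1\alpha_2\chi(q)=\alpha_3\alpha_4\chi(q)=1$, contrary to the choice of $q$. So, after adding $q$ to $S$, we again have $Z_S(1)\ne0$ for some $\beta\in I^0(\chi)$ and some arithmetic $\omega$.

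\emph{Conclusion.} For these data $Z(s)$ is holomorphic at $s=1$, hence so is $L^S(s,\sigma\otimes\chi)$. The same applies to $\sigma\otimes\ep$. The product \eqref{factor} does not vanish at $s=1$ (\cite{Sha}), so neither factor does. Now \eqref{euler} gives
\[\pi Z(1)\sim\pi\cdot\pi^{-5}\cdot\pi^{-2}\,L^S(1,\sigma\otimes\chi)\,Z_S(1).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Both $c^*M$ and the Poincar\'e dual $M'={}^t\mathbf eH^4(Y)$ are copies of the motive of $\Pi^\vee$. Composing $c^*$ with a Hecke operator over $\Qb$, we get an isomorphism $j:M\to M'$. It respects the Betti and de Rham structures, the Hodge decomposition and $F_\infty$. By Lemma \ref{stable} it also respects $\Fc$. Define a perfect bilinear form on $M_\C$ by
\[b(x,y)=(2\pi i)^{-4}\int_{Y(\C)}x\wedge jy .\]
It has values in $\Qb$ on $M_{dR}$ and in $\pi^{-4}\Qb$ on $M_B$. Write $\Gr$ for the Gram determinant of $b$ on a family of vectors. A $\Qb$-line in $\det(M^{2,2})^\kappa$ is determined by its Gram determinant modulo $\Qb^\times$. So it suffices to compare the Gram determinants of the two sides. Put $\mathscr L=L^S(1,\Pi,\wedge^2\otimes\chi_F)$, which is also the value for $\Pi^\vee$.

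\emph{The regulator.} The space $(M^{2,2})^\kappa$ has a basis $\omega_i=\omega_i^++\kappa F_\infty\omega_i^+$, where $\omega_1^+$ and $\omega_2^+$ are arithmetic forms in the two summands of $\Hc_+$. By Lemma \ref{stable} and Theorem \ref{period},
\[\Gr(\omega_1,\omega_2)\sim(\pi^{-10}Q_3Q_4)^2 .\]
Apply Theorem \ref{integral} to $\Pi^\vee$, with $K$ small enough to fix the test vectors. The two summands are irreducible and non-isomorphic. So there are Hecke operators over $\Qb$ which send one $j\omega_i^+$ to a test vector and kill the other. By \eqref{current} we obtain $z_1,z_2\in\mathbf e\mathscr Z_\chi$ with
\[b(\reg z_i,\omega_k)=0\quad(i\ne k),\qquad b(\reg z_i,\omega_i)\sim\pi^{-4}\cdot\pi^2\cdot\pi^{-6}\mathscr L_i ,\]
where $\mathscr L_1\mathscr L_2=\mathscr L$ by \eqref{factor}. These classes extend to $\overline Y$ by Proposition \ref{extend}, and
\[\Gr(\reg z_1,\reg z_2)\sim\frac{(\pi^{-16}\mathscr L)^2}{\Gr(\omega_1,\omega_2)}\sim\frac{\mathscr L^2}{\pi^{12}(Q_3Q_4)^2}.\]

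\emph{Deligne's line.} Let $y_1,\dots,y_4$ be an algebraic basis of $M^{2,2}$, so that $\Gr(y)\sim1$. Let $\eta_1,\dots,\eta_4$ be the union of algebraic bases of $M^{0,4}$ and $M^{1,3}$, and put $x_i=\eta_i-\kappa F_\infty\eta_i$. The wedge of the $x_i$ and $y_i$ generates $\det(M_{dR}/\operatorname{Fil}^3)$.

We have $b(x_i,x_k)=-2\kappa\,b(\eta_i,F_\infty\eta_k)$. The complex conjugate of $jF_\infty\eta_k$ is an algebraic form of the same type as $\eta_k$, by \S\ref{periods}. With \eqref{dual} this gives
\[\Gr(x)\sim(Q_0Q_1)^2\sim(Q_3Q_4)^{-2}.\]
The $x_i$ are orthogonal to the $y_k$, and together they span the orthogonal sum $(M^{2,2})^\kappa\oplus M_\C^{-\kappa}$. The space $(2\pi i)^3M_B^{-\kappa}$ has dimension $6$, and $b$ takes values in $\pi^2\Qb$ on it. Therefore
\[\Gr\big(\mathscr D(M,\chi)\big)\sim\frac{\Gr(x)\Gr(y)}{\pi^{12}}\sim\frac1{\pi^{12}(Q_3Q_4)^2}.\]
The two Gram determinants differ by $\mathscr L^2$, which proves the theorem.\qed

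\subsection{Final remarks}
Formula \eqref{ral} shows that $L(\frac12,\Pi\otimes\xi_F^{-1})\ne0$. So every $\Pi$ as above has an anticyclotomic twist of finite order with non-zero central value. This adds control of the infinity type to the non-vanishing theorem of \cite{JZ} for these $\Pi$.

If $E/\Q$ is an elliptic curve without complex multiplication, the base change to $F$ of its symmetric cube satisfies our assumptions. In that case
\[L^S(1,\Pi,\wedge^2\otimes\chi_F)=L^S(1,\chi_F)\,L^S(3,\Sym^4E_{/F}\otimes\chi_F),\]
and Theorem \ref{A} applies to every $\chi$ with $\chi^2\ne1$, the motive being realised in $H^4(Y)$.

\appendix
\section{Proof of Proposition \ref{zeta}}\label{app}

We embed the integral in a family in which it reduces to a spherical transform. Let
\[\Delta(h)=\det(1+hh^*)/16=x_1x_2,\]
and let $\mathscr R$ be the $\Qb$-algebra generated by $\Delta^{-1}$ and the entries of $h$ and $\bar h$. The formula for the moments of a Gaussian shows that $\mathsf m(h)=\langle h\phi_\infty,\phi_\infty\rangle$ lies in $\mathscr R$ and is $O(\Delta^{-2})$. As $\mathsf c$ is tempered, the integral
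\[Z_\infty(s)=\int_{U(\R)}\mathsf m\,\Delta^{-s}\,\mathsf c\,dh\]
is continuous for $\operatorname{Re}s\ge0$ and holomorphic for $\operatorname{Re}s>0$. It suffices to show that $Z_\infty(s)\in\Qb(s)$ for $\operatorname{Re}s$ large.

\subsection{Reduction to the spherical principal series}
Let $I_y$, for $y=(y_1,y_2)$, be the spherical principal series of $U(\R)$ with infinitesimal character $(\pm y_1,\pm y_2)$. Put $y^0=(\frac32,\frac12)$.

The irreducible representations with the infinitesimal character of $I_{y^0}$ correspond to the orbits of $K_{\infty,\C}$ on the flag variety, since all stabilisers are connected. A generic representation has empty $\tau$-invariant (\cite{Vog}), while every orbit which is not closed has a descent. So the generic ones are the two generic discrete series. The representation $I_{y^0}$ has a generic subquotient for each Whittaker datum, hence it has ${+}{-}{+}{-}$ as a subquotient.

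Realise all $I_y$ on the same space of polynomial functions on $K_\infty$. The Lie algebra acts polynomially in $y$, over $\Qb$. We conclude that $\mathsf c=\mathsf c_{y^0}$, where $\mathsf c_y(h)=\langle I_y(h)v',v''\rangle$ for fixed algebraic vectors $v',v''$.

\subsection{The spherical transform}
For generic $y$, the representation $I_y$ is irreducible. So $\mathsf c_y$ is obtained from the spherical function $\varphi_y$ by left and right invariant differential operators with coefficients in $\Qb(y)$. For $\operatorname{Re}s$ large we may integrate by parts and average over $K_\infty\times K_\infty$. Both operations preserve $\mathscr R[s]\Delta^{-s}$, and the bi-invariant elements of $\mathscr R$ are Laurent polynomials in $x_1,x_2$.

The formula of Berezin and Karpelevich (\cite{Hoo}) expresses $\varphi_y$ through Legendre functions:
\[\varphi_y=\frac{\det\big(P_{y_k-1/2}(2x_i-1)\big)_{i,k}}{(y_1^2-y_2^2)(x_1-x_2)} .\]
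Moreover
\[\gamma(s,y_k):=\int_1^\infty x^{-s}P_{y_k-1/2}(2x-1)\,dx=\frac{\Gamma(s-\frac12+y_k)\,\Gamma(s-\frac12-y_k)}{\Gamma(s)^2},\]
and shifting $s$ by an integer multiplies $\gamma$ by a rational function. Hence
\[\int_{U(\R)}\mathsf m\,\Delta^{-s}\,\mathsf c_y\,dh=r(s,y)\,\gamma(s,y_1)\,\gamma(s,y_2),\qquad r\in\Qb(s,y).\]
For $\operatorname{Re}s$ large and $y$ near $y^0$, the left side is holomorphic and the factors $\gamma$ are holomorphic and non-zero. So $r$ is regular there, and $r(s,y^0)\in\Qb(s)$. Finally,
\[\gamma(s,\tfrac12)=\frac1{s-1},\qquad\gamma(s,\tfrac32)=\frac s{(s-1)(s-2)} .\]
Thus $Z_\infty(s)\in\Qb(s)$, as required.\qed

\end{document}
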